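\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\HH}{\mathcal H}
\newcommand{\Hb}{\overline{\mathcal H}}
\newcommand{\EE}{\mathcal E}
\newcommand{\BB}{\mathcal B}
\newcommand{\MM}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\del}{\partial}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Eventual regularity of K-energy minimizing movements]{Eventual regularity and smooth convergence of K-energy minimizing movements}
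\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a K\"ahler class containing an extremal metric, the $K$-energy minimizing movement from any smooth initial metric is a smooth Calabi flow after a finite time. Modulo the flow of the extremal vector field, it converges exponentially in $C^\infty$ to an extremal metric. The proof rests on an $L^p$ estimate for the volume ratio, valid in every K\"ahler class, and on a consistency theorem which is stable under perturbations in the Mabuchi distance. For arbitrary initial data in the metric completion we obtain convergence in distance, and we show that all such data eventually become smooth if and only if the complex dimension is at most two.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M^{2n},\omega,J)$ is a compact connected K\"ahler manifold, and $\HH$ is the space of smooth functions $\phi$ with $\omega_\phi=\omega+\ddb\phi>0$. We write $s_\phi$ for the trace of the Ricci form of $\omega_\phi$, $\bar s$ for its average, and $\mu_\phi=\omega_\phi^n/\int_M\omega^n$. The \emph{Calabi flow} \cite{Cal}
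\begin{equation}
\frac{\del}{\del t}\phi=s_\phi-\bar s
\end{equation}
is the gradient flow of the $K$-energy $\nu$ for the Mabuchi distance $d$. Streets \cite{S1} constructed a global weak solution, the \emph{$K$-energy minimizing movement} (KEMM), from every point of the completion $\Hb$ of $(\HH,d)$. In \cite{S2} he proved that it agrees with the smooth flow while the latter exists, and that it converges weakly to a minimizer of the extended $K$-energy $\bar\nu$ when there is one. It is now known that the smooth flow can become singular in finite time, even in the Fubini--Study class of $\mathbb{CP}^{10}$ \cite{OAI}. In this paper we show that the KEMM recovers from such singularities whenever the class contains an extremal metric.

For $\phi\in\Hb$ and $p>1$ put
\[
L_p(\phi)=1+\log\|f_\phi\|_{L^p(\mu_0)}\in[1,\infty],\qquad\text{where }\mu_\phi=f_\phi\,\mu_0,
\]
with $L_p(\phi)=\infty$ if $\mu_\phi$ has no density. Our first theorem extends the consistency theorem \cite[Theorem 1.1]{S2} from equal initial data to initial data which are only close in distance.

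\begin{thm}\label{consthm}
Let $\psi_t$, $0\le t\le T$, be a smooth Calabi flow, and fix $0<\tau<T$ and $p>1$. There are positive constants $c$ and $C_m$, $m\geq0$, with the following property. If $\phi_0\in\Hb$ satisfies $L_p(\phi_0)<\infty$ and
\[
\eps:=d(\phi_0,\psi_0)\le c\,L_p(\phi_0)^{-2n-10},
\]
then the KEMM $\phi_t$ is a smooth Calabi flow on $[\tau,T]$, and there $\|\phi_t-\psi_t\|_{C^m}\le C_m\eps^{1/2}$ for all $m$. If $n\le2$, the same conclusion holds for every $\phi_0\in\Hb$ with $\eps\le c$.
\end{thm}

The quantity $L_p$ is controlled for all time by the following a priori estimate. It assumes nothing about curvature or about the K\"ahler class, and it holds across singular times.

\begin{thm}\label{volthm}
Let $1<p<\frac{n+2}{n+1}$. There is $C=C(M,\omega,J,p)$ such that every KEMM satisfies
\[
L_p(\phi_t)+\osc_M\phi_t\le C\,(L_p(\phi_0)+t)\qquad\text{for all }t\ge0.
\]
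\end{thm}

We turn to convergence. If $\omega_\psi$ is extremal, let $\sigma_t$ be the flow of the real holomorphic vector field $\re\nabla^{1,0}s_\psi$. It acts on potentials by $\phi\mapsto\sigma_t^\star\phi$ (see \S\ref{convsec}), and it is the identity when $s_\psi$ is constant.

\begin{thm}\label{convthm}
Suppose $[\omega]$ contains an extremal metric $\omega_\psi$, and let $\phi_t$ be the KEMM with initial condition $\phi_0\in\Hb$.
\begin{enumerate}
\item There is an extremal potential $\phi_\infty\in\HH$ with $d(\sigma_{-t}^\star\phi_t,\phi_\infty)\to0$.
\item Assume that $\phi_0\in\HH$, or more generally that $L_p(\phi_0)<\infty$ for some $p>1$, or that $n\le2$. Then there is $T_0<\infty$ such that $\phi_t$ is a smooth Calabi flow on $[T_0,\infty)$, and
\[
\|\sigma_{-t}^\star\phi_t-\phi_\infty\|_{C^m}\le C_me^{-ct}\qquad\text{for all }t\geq T_0,\ m\ge0.
\]
The rate $c>0$ depends only on $\psi$.
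\end{enumerate}
\end{thm}

No symmetry of $\phi_0$ is required. Minimizers of $\bar\nu$ are smooth with constant scalar curvature \cite{CC2}, so the hypothesis of Streets' convergence theorem \cite[Theorem 1.8]{S2} is the special case $\sigma_t=\mathrm{id}$. For smooth solutions we obtain at once the convergence predicted by Donaldson \cite{Don}.

\begin{cor}
If $[\omega]$ contains a constant scalar curvature metric, then every smooth Calabi flow on $[0,\infty)$ converges exponentially in $C^\infty$ to such a metric. If $[\omega]$ contains an extremal metric, the same holds modulo $\sigma_t$, with an extremal limit.
\end{cor}

By \cite{OAI} the waiting time $T_0$ cannot be removed, even for smooth data. The next theorem shows that for $n\geq3$ some hypothesis on $\phi_0$ is also necessary in Theorem \ref{convthm}(2). Here $\EE^q$ is the finite energy class, and $\EE^2=\Hb$.

\begin{thm}\label{negthm}
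Let $n\ge3$ and $2\le q<n$. In any K\"ahler class, for $\phi_0$ in a residual subset of $\EE^q$, the KEMM $\phi_t$ is an unbounded function on $M$ for every $t\ge0$.
\end{thm}

\begin{rmk}
The closest earlier result is due to Berman, Darvas and Lu \cite{BDL1,BDL2}. When a constant scalar curvature metric exists, they proved that every KEMM converges to one in the weaker distance $d_1$ and in entropy. They also suggested that every KEMM is smooth for $t>0$, which Theorem \ref{negthm} excludes on every manifold of dimension at least three. Smooth convergence was known near a canonical metric \cite{CH,HZ}, and under global existence together with $n=2$ or curvature bounds \cite{He,LWZ}. Smoothing of rough data was known for metrics $L^\infty$-close to a smooth one \cite{HeZ} and for invariant data on two-dimensional complex tori \cite{Hu}. On surfaces with a constant scalar curvature metric, Li and Wang \cite{LW} recently proved global existence for small Calabi energy. We use their regularity theorem for the resolvent.
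\end{rmk}

\begin{rmk}
For $n\ge3$ we do not decide whether Theorem \ref{convthm}(2) extends to all bounded initial data, or to $\EE^q$ with $q\ge n$. We also do not address Donaldson's picture in classes without an extremal metric.
\end{rmk}

The paper is arranged as follows. Background and some preliminary estimates are collected in \S\ref{revsec}. In \S\ref{volsec} we prove Theorem \ref{volthm} by means of a Lyapunov functional. In \S\ref{conssec} we prove Theorem \ref{consthm}, by approximating the KEMM with smooth flows at a superlinear rate. Theorems \ref{convthm} and \ref{negthm} are proved in \S\ref{convsec}.

\section{Review of K-energy minimizing movements}\label{revsec}

We identify real $(1,1)$-forms with Hermitian forms, and use $\Delta=g^{i\bar j}\del_i\del_{\bar j}$ and $\del\xi\cdot\del\zeta=\re g^{i\bar j}\xi_i\zeta_{\bar j}$. A \emph{bounded family} is a set of $\psi\in\HH$ bounded in $C^4$, with $\omega_\psi\ge c\,\omega$ for a fixed $c>0$. Constants attached to a smooth potential $\psi$ in this section are uniform on bounded families. We write $\|\cdot\|_k$ for the Sobolev norm $W^{k,2}(M,\omega)$ and $D^+$ for the upper right derivative. Standard pluripotential theory is taken from \cite{GZ}.

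\subsection{The space of K\"ahler metrics}

We use Darvas' description \cite{Dar1,Dar2}. The completion of $\HH$ in the $L^q$ path metric $d_q$ is the class $\EE^q$ of $\omega$-plurisubharmonic functions, and
\begin{equation}\label{darvas}
C^{-1}d_q(\chi,\psi)\le\|\chi-\psi\|_{L^q(\mu_\chi+\mu_\psi)}\le C\,d_q(\chi,\psi).
\end{equation}
We have $d=d_2\le d_q$ for $q\geq2$, and $\Hb=\EE^2$ is a CAT(0) space. Its geodesic $\gamma_\theta$, $0\le\theta\le1$, from $\psi$ to $\chi$ is the plurisubharmonic one. It has constant $d_q$-speed if $\psi,\chi\in\EE^q$, and $\|\gamma_\theta-\psi\|_\infty\le\theta\|\chi-\psi\|_\infty$. Convergence in $d$ implies $L^1$ convergence of potentials and weak convergence of the measures $\mu_\phi$. Hence $L_p$ is lower semicontinuous, as is the entropy $H(\chi|\psi)=\int\log(\mu_\chi/\mu_\psi)\,\mu_\chi$ in $\chi$.

Let $\psi\in\HH$, $\chi\in\Hb$ and $u=\chi-\psi$. The Monge--Amp\`ere energy $E$ is the primitive of $\mu_\phi$ with $E(0)=0$. It is $d$-continuous, and
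\begin{equation}\label{conc}
\int u\,\mu_\chi\le E(\chi)-E(\psi)\le\int u\,\mu_\psi .
\end{equation}
Put $I(\chi,\psi)=\int u\,(\mu_\psi-\mu_\chi)$. Integration by parts writes $I$ as a sum of the nonnegative terms $\int\sqrt{-1}\del u\wedge\bar\del u\wedge\omega_\chi^j\wedge\omega_\psi^{n-1-j}/\int\omega^n$. Since $(x-1)^2/(x+1)\le2(x\log x-x+1)$, we have
\begin{equation}\label{hell}
\Big|\int\xi\,(\mu_\chi-\mu_\psi)\Big|\le\|\xi\|_{L^2(\mu_\chi+\mu_\psi)}\sqrt{2H(\chi|\psi)},\qquad \mu_\chi(\{\mu_\chi>2\mu_\psi\})\le CH(\chi|\psi).
\end{equation}
In particular
\begin{equation}\label{Ibound}
\frac1n\int|\del u|_\psi^2\,\mu_\psi\le I(\chi,\psi)\le C\,d(\chi,\psi)\sqrt{H(\chi|\psi)}.
\end{equation}
For $\chi\in\HH$ the Chen--Tian formula reads
\[
\nu(\chi)-\nu(\psi)=H(\chi|\psi)+\int_0^1\!\!\int u\,\big(\bar s-\tr_{\omega_{\psi+\theta u}}\Ric(\omega_\psi)\big)\mu_{\psi+\theta u}\,d\theta .
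\]
After an integration by parts, the $\theta$-derivative of the inner integral is bounded by $CI$. Thus
\begin{equation}\label{CT}
\Big|\nu(\chi)-\nu(\psi)-H(\chi|\psi)+\int(s_\psi-\bar s)u\,\mu_\psi\Big|\le C\,I(\chi,\psi).
\end{equation}

For $\psi,\chi\in\HH$ let $\log_\psi\chi=\dot\gamma_0$ be the initial velocity of Chen's geodesic from $\psi$ to $\chi$ \cite{Chen}. It satisfies
\begin{equation}\label{logfacts}
\|\log_\psi\chi\|_{L^2(\mu_\psi)}=d(\psi,\chi),\quad\int\log_\psi\chi\,\mu_\psi=E(\chi)-E(\psi),\quad\inf u\le\log_\psi\chi\le u .
\end{equation}
Along a smooth path $\psi_t$ in $\HH$, the function $d^2(\psi_t,\chi)$ is $C^1$, with
\begin{equation}\label{firstvar}
\frac{d}{dt}\,\frac12d^2(\psi_t,\chi)=-\int\dot\psi_t\,\log_{\psi_t}\chi\;\mu_{\psi_t};
\end{equation}
see \cite{Chen}, \cite[Lemma 3.13]{S1} and \cite[Lemma 2.2]{LW}.

\begin{lemma}\label{loglemma}
The map $\log_\psi$ extends to a $1$-Lipschitz map $\Hb\to L^2(\mu_\psi)$. Formulas \eqref{logfacts} and \eqref{firstvar} remain valid, and the right side of \eqref{firstvar} is continuous in $(t,\chi)$. Along the geodesic from $\psi$ to $\chi$ we have $\log_\psi\gamma_\theta=\theta\log_\psi\chi$.
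\end{lemma}

\begin{proof}
Take $\psi_t=\psi+t\xi$ with $\xi$ smooth. Reshetnyak's inequality in a CAT(0) space gives
\[
d^2(\psi_t,\chi)-d^2(\psi_t,\chi')-d^2(\psi,\chi)+d^2(\psi,\chi')\le2\,d(\psi,\psi_t)\,d(\chi,\chi').
\]
Differentiating at $t=0$ proves the Lipschitz bound. Now approximate $\chi$ by a decreasing sequence in $\HH$. Then \eqref{logfacts} passes to the limit, and the right side of \eqref{firstvar} converges locally uniformly in $t$. Finally,
\[
(1-\theta)d^2(\psi_t,\psi)+\theta d^2(\psi_t,\chi)-\theta(1-\theta)d^2(\psi,\chi)-d^2(\psi_t,\gamma_\theta)
\]
is nonnegative and vanishes at $t=0$. So its derivative vanishes there for every $\xi$, which is the last claim.
\end{proof}

We set $\varrho(\psi,\chi)=u-\log_\psi\chi$. By \eqref{conc} and \eqref{logfacts},
\begin{equation}\label{rho}
\varrho\ge0,\qquad\int\varrho\,\mu_\psi=\int u\,\mu_\psi-E(\chi)+E(\psi)\le I(\chi,\psi).
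\end{equation}

\subsection{Minimizing movements}

The functional $\bar\nu$ is the largest lower semicontinuous extension of $\nu$ to $\Hb$, and it is geodesically convex \cite{BB,BDL1,S1}. The resolvent $W_\tau\phi$ is the minimizer of $\bar\nu+d^2(\cdot,\phi)/2\tau$, and the KEMM is $\phi_t=\lim_{N\to\infty}W_{t/N}^N\phi_0$.

\begin{thm}[\cite{May,S1,S2}]\label{MM}
The maps $W_\tau$ and $\phi_0\mapsto\phi_t$ are $1$-Lipschitz. The latter form a continuous semigroup, and smooth Calabi flows are KEMMs. For $\chi\in\Hb$ with $\bar\nu(\chi)<\infty$, $t\geq0$ and $h>0$,
\begin{equation}\label{evi}
d^2(\phi_{t+h},\chi)\le d^2(\phi_t,\chi)-2h\big(\bar\nu(\phi_{t+h})-\bar\nu(\chi)\big).
\end{equation}
\end{thm}

The next result is \cite[Theorem 2.1, Lemma 2.2, Proposition 2.3]{LW}. Related constructions appear in \cite{His,Zh}.

\begin{thm}[Li--Wang]\label{LW}
Let $\phi\in\HH$, $\tau>0$ and $\psi=W_\tau\phi$. Then $\psi\in C^{4,\alpha}$, $\omega_\psi>0$ and $E(\psi)=E(\phi)$. If $\psi_j\in\HH$ converge to $\psi$ in $C^4$, then $\log_{\psi_j}\phi\to-\tau(s_\psi-\bar s)$ uniformly.
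\end{thm}

For $\psi\in\HH$ and $\chi\in\Hb$, the convexity of the $K$-energy is measured by
\[
\BB(\psi,\chi)=\bar\nu(\chi)-\nu(\psi)+\int(s_\psi-\bar s)\log_\psi\chi\;\mu_\psi .
\]

\begin{lemma}\label{breg}
We have $\BB(\psi,\chi)\ge0$, $\BB(\psi,\gamma_\theta)\le\theta\BB(\psi,\chi)$, and
\begin{equation}\label{bregent}
\BB(\psi,\chi)\ge\tfrac12H(\chi|\psi)-C\,d^2(\psi,\chi).
\end{equation}
If $\phi_t$ is a KEMM and $\psi_t$ is a smooth Calabi flow, then
\begin{equation}\label{diss}
D^+d^2(\phi_t,\psi_t)\le-2\BB(\psi_t,\phi_t).
\end{equation}
\end{lemma}

\begin{proof}
For $\chi\in\HH$, nonnegativity is the slope inequality of \cite[Theorem 1.1, Lemma 3.5]{BB}. Also \eqref{CT} and \eqref{rho} give $\BB\ge H-CI$, and \eqref{bregent} follows from \eqref{Ibound}. Both inequalities extend to $\Hb$ by choosing $\chi_j\to\chi$ with $\nu(\chi_j)\to\bar\nu(\chi)$. The bound along geodesics follows from convexity and Lemma \ref{loglemma}. By \eqref{evi} and \eqref{firstvar}, the difference $d^2(\phi_{t+h},\psi_{t+h})-d^2(\phi_t,\psi_t)$ is at most
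\[
-2h\big(\bar\nu(\phi_{t+h})-\nu(\psi_t)\big)-2\int_t^{t+h}\!\!\int(s_{\psi_r}-\bar s)\log_{\psi_r}\phi_{t+h}\;\mu_{\psi_r}\,dr .
\]
Divide by $h$ and use the lower semicontinuity of $\bar\nu$ to get \eqref{diss}.
\end{proof}

\subsection{Pluripotential estimates}

Recall Tian's estimate \cite{Tian}: there is $\alpha>0$ with $\int e^{\alpha(\sup v-v)}\mu_0\le C$ for all $\omega$-plurisubharmonic $v$. Recall also Ko{\l}odziej's theorem \cite{Kol}: a probability density in $L^q$, $q>1$, equals $f_v$ for some $v$ whose oscillation is bounded in terms of $q$ and the $L^q$ norm. The following lemma uses an auxiliary Monge--Amp\`ere equation in the manner of \cite{CC1,GPT}. Part (3) is a form of the Moser--Trudinger inequality of \cite{DGL}.

\begin{lemma}\label{pluri}
Let $p>1$ and $\psi\in\HH$. Let $\chi\in\Hb$ with $\mu_\chi$ absolutely continuous, and put $u=\chi-\psi$.
\begin{enumerate}
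\item $\osc\chi\le CL_p(\chi)$, where $C$ depends only on $\omega$ and $p$.
\item If $d(\chi,\psi)\le\delta\le D$, then $\sup u\le C\delta^{\frac1{n+1}}$ and $\|u\|_\infty\le CL_p(\chi)\delta^{\frac1{n+1}}$.
\item If moreover $n\le2$, then $\int e^{c\,u_-^2/\delta}\mu_\psi\le C$, where $u_-=\max(-u,0)$.
\end{enumerate}
The constants in {\rm(2)} and {\rm(3)} may depend on $D$.
\end{lemma}

\begin{proof}
Suppose $k>0$ and $\mu_\chi(u<-k)\le m\le2^{-n}$. Let $v$ be a potential of full Monge--Amp\`ere mass with
\[
\mu_v=m^{-1}1_{\{u<-k\}}\mu_\chi+c'\mu_0,\qquad\sup(v-\psi)=0,
\]
where $c'\in[0,1]$ normalizes the mass. When the density is in some $L^q$, $q>1$, we take Ko{\l}odziej's solution. Put $\tilde v=\psi+m^{1/n}(v-\psi)-k$. On $U=\{\chi<\tilde v\}\subset\{u<-k\}$ we have $\mu_{\tilde v}\ge\mu_\chi+2^{-n}\mu_\psi$. The comparison principle gives $\mu_{\tilde v}(U)\le\mu_\chi(U)$. Hence $U$ has measure zero, and
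\begin{equation}\label{aux}
u\ge-k+m^{1/n}(v-\psi).
\end{equation}

(1) Take $\psi=0$, $\sup\chi=0$ and $q=(1+p)/2$. By Tian's estimate and H\"older's inequality, $\|f_\chi1_{\{\chi<-k\}}\|_{L^q}\le2^{-n}$ for $k=CL_p(\chi)$. With $m=2^{-n}$ we get $\|f_v\|_{L^q}\le2$, so $v\ge-C$. Now apply \eqref{aux}.

(2) The sub-mean value inequality gives $\sup u\le Cr^2+Cr^{-2n}\delta$ for small $r$, which proves the first bound. For the second we may assume by (1) that $\delta$ is small. By \eqref{darvas}, $\mu_\chi(u<-k)\le C\delta^2/k^2$, so we can take $k=\delta^{1/2}$ and $m=C\delta$. By (1), $\osc v\le C(L_p(\chi)+|\log\delta|)$, and \eqref{aux} gives the claim.

(3) For $k\ge C\delta$ take $m=C\delta^2/k^2$, so that $m^{1/n}\le C\delta/k$. Then \eqref{aux} and Tian's estimate give $\mu_\psi(u<-2k)\le Ce^{-ck^2/\delta}$. This bound is trivial for $k\le C\delta$. Integrating in $k$ proves (3), with a smaller $c$.
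\end{proof}

\section{The Volume Ratio Estimate}\label{volsec}

Fix $0<a<\frac1{n+1}$. Choose $\lambda>0$ so large that
\[
\beta=a\,(\Ric(\omega)+\lambda\omega)
\]
is a K\"ahler form whose curvature satisfies $R^\beta(X,\bar X,Y,\bar Y)\le|X|_\beta^2|Y|_\beta^2$. This is possible because $\beta/(a\lambda)\to\omega$ smoothly as $\lambda\to\infty$. For $\phi\in\HH$ define
\[
\ell=a(\log f_\phi-\lambda\phi),\qquad w=e^\ell,\qquad\Xi(\phi)=\int w\,\mu_\phi .
\]
The differential of $\Xi$ is
\begin{equation}\label{dXi}
\Xi'_\phi[\xi]=\int\xi\,\big((1+a)\Delta_\phi w-a\lambda w\big)\mu_\phi .
\end{equation}
Exponential weights of this kind appear in the elliptic estimates of Chen and Cheng \cite{CC1}. The point of the next proposition is that no curvature bound on $\omega_\phi$ is needed.

\begin{prop}\label{lyap}
There is $A=A(\omega,a,\lambda)$ such that $\Xi'_\phi[s_\phi-\bar s]\le A\,\Xi(\phi)$ for all $\phi\in\HH$.
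\end{prop}

\begin{proof}
We compute in unitary frames for $\omega_\phi$, whose Ricci form is denoted $\Ric$. Write $\av{F}=\int Fw\,\mu_\phi$. For real $(1,1)$-forms write $\eta\cdot\eta'=\eta_{i\bar j}\eta'_{j\bar i}$ and $\eta[\ell]=\eta_{i\bar j}\ell_{\bar i}\ell_j$. Put $P=\Ric+\lambda\omega_\phi$ and $b=\tr\beta$. Then
\[
\Theta:=\ddb\ell=\beta-aP .
\]
If $\eta$ is closed, then $\nabla_{\bar i}\eta_{i\bar j}=\nabla_{\bar j}\tr\eta$, and two integrations by parts give
\begin{equation}\label{closed}
\int\tr\eta\,\Delta w\,\mu_\phi=\int\eta_{i\bar j}w_{j\bar i}\,\mu_\phi=\av{\eta\cdot\Theta+\eta[\ell]}.
\end{equation}

We expand two squares. The Bochner formula and an integration by parts give, respectively,
\begin{align*}
\int w_{ij}\ell_{\bar i\bar j}\,\mu_\phi&=\av{(\tr\Theta)^2+|\del\ell|^2\tr\Theta-\Ric[\ell]},\\
\int w_{ij}\ell_{\bar i}\ell_{\bar j}\,\mu_\phi&=-\av{\Theta[\ell]+|\del\ell|^2\tr\Theta}.
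\end{align*}
Since $w_{ij}=w(\ell_{ij}+\ell_i\ell_j)$, their sum is
\begin{equation}\label{sq1}
0\le\av{|\ell_{ij}+\ell_i\ell_j|^2}=\av{(\tr\Theta)^2-(\Theta+\Ric)[\ell]}.
\end{equation}

Next let $\iota:(M,\omega_\phi)\to(M,\beta)$ be the identity map, with differential $\iota_j$ and symmetric Hessian $\iota_{ij}$. Then $b=|\iota_j|^2$ and $b_i=\beta(\iota_{ij},\overline{\iota_j})$. The Chern--Lu formula and the choice of $\lambda$ give $\Delta b\ge|\iota_{ij}|^2+\Ric\cdot\beta-b^2$. Pointwise,
\[
|\iota_{ij}+\ell_i\iota_j+\ell_j\iota_i|^2=|\iota_{ij}|^2+4\,\del b\cdot\del\ell+2b|\del\ell|^2+2\beta[\ell].
\]
Let $N=\int b\,\Delta w\,\mu_\phi$. Then
\[
\av{|\iota_{ij}|^2}\le N+\av{b^2-\Ric\cdot\beta},\qquad\av{\del b\cdot\del\ell}=-N,\qquad\av{b|\del\ell|^2}=N-\av{b\tr\Theta}.
\]
By \eqref{closed} we also have $N=\av{\beta\cdot\Theta+\beta[\ell]}$. Integrating the square therefore yields
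\begin{equation}\label{sq2}
0\le\av{\beta[\ell]-\beta\cdot(\Theta+\Ric)+b^2-2b\tr\Theta}.
\end{equation}

Add \eqref{sq1} and \eqref{sq2}, using $\tr\Theta-b=-a\tr P$ and $\Theta+\Ric=\beta+(1-a)P-\lambda\omega_\phi$. We get
\[
(1-a)\av{P[\ell]+P\cdot\beta}\le\av{a^2(\tr P)^2-|\beta|^2+\lambda(|\del\ell|^2+b)}.
\]
From $\int\Delta w\,\mu_\phi=0$ we have $\av{|\del\ell|^2+b}=a\av{\tr P}$. Since $\tr P=s_\phi+n\lambda$, \eqref{closed} with $\eta=P$ gives $\int s_\phi\Delta w\,\mu_\phi=\av{P\cdot\beta-a|P|^2+P[\ell]}$. As $|P|^2\ge(\tr P)^2/n$, we conclude that
\[
(1-a)\int s_\phi\,\Delta w\,\mu_\phi\le\av{-\frac an\big(1-(n+1)a\big)(\tr P)^2+a\lambda\tr P}.
\]
The quadratic coefficient is negative. By \eqref{dXi}, $\Xi'_\phi[s_\phi-\bar s]\le\av{-c(\tr P)^2+C|\tr P|+C}\le A\,\Xi(\phi)$.
\end{proof}

To carry this inequality over to minimizing movements we need the convexity of $\Xi$. The computation is modelled on those for the $K$-energy in \cite{Chen,BB,CLP}.

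\begin{prop}\label{convex}
For $\psi,\phi\in\HH$ we have $\Xi(\phi)\ge\Xi(\psi)+\Xi'_\psi[\log_\psi\phi]$.
\end{prop}

\begin{proof}
Let $\gamma_\theta$ be any smooth path in $\HH$. Regard it as a function on $M\times[0,1]\times S^1$, with complex coordinate $z=\theta+\sqrt{-1}\theta'$, and put
\[
\Omega=\omega+\ddb\gamma,\qquad Z=2\del_z-\nabla^{1,0}\dot\gamma,\qquad\kappa=\ddot\gamma-|\del\dot\gamma|^2 .
\]
Then $Z$ is $\Omega$-orthogonal to $M$ and $\Omega(Z,\bar Z)=\kappa$. Write $F_{Z\bar Z}$ for the complex Hessian of $F$ evaluated on $Z$. Integrating $\ddb w\wedge\Omega^n$ over the fibres gives
\[
\frac{d^2}{d\theta^2}\Xi(\gamma_\theta)=\int(w_{Z\bar Z}+\kappa\Delta w)\,\mu_\gamma .
\]
The Bochner formula for $\Delta|\del\dot\gamma|^2$ gives $(\log f_\gamma)_{Z\bar Z}=\Delta\kappa+|\dot\gamma_{ij}|^2+\Ric(\omega)(Z,\bar Z)$. Also $\gamma_{Z\bar Z}=\kappa-\omega(Z,\bar Z)$. Since $\beta\geq0$, we obtain $w_{Z\bar Z}\ge w\,\ell_{Z\bar Z}\ge aw(\Delta\kappa-\lambda\kappa)$. Hence
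\begin{equation}\label{second}
\frac{d^2}{d\theta^2}\Xi(\gamma_\theta)\ge\int\kappa\,\big((1+a)\Delta w-a\lambda w\big)\mu_\gamma .
\end{equation}

For small $\eps>0$ let $\gamma^\eps$ be the path from $\psi$ to $\phi$ with $\kappa\,\mu_\gamma=\eps e^{\lambda\gamma}\mu_0$, that is, $\kappa=\eps e^{-\ell/a}$. This is a Dirichlet problem for a nondegenerate Monge--Amp\`ere equation. It has the smooth strict subsolution $\underline\gamma=(1-\theta)\psi+\theta\phi-C\theta(1-\theta)$, so it has a smooth solution by \cite[Theorem 1.1]{GL}. The solution is unique, hence $S^1$-invariant.

Along $\gamma^\eps$ we have $\int\kappa\Delta w\,\mu_\gamma=a^{-1}\int\kappa w|\del\ell|^2\mu_\gamma\ge0$. Since $\gamma^\eps$ is bounded above uniformly and $a<1$,
\[
\int\kappa w\,\mu_\gamma=\eps\int f_\gamma^a\,e^{(1-a)\lambda\gamma}\mu_0\le C\eps .
\]
So \eqref{second} gives $\Xi(\phi)\ge\Xi(\psi)+\Xi'_\psi[\dot\gamma^\eps_0]-C\eps$. Let $\gamma^0$ be Chen's geodesic. The comparison principle gives $(1-\delta)\gamma^0+\delta\underline\gamma\le\gamma^\eps\le\gamma^0$ with $\delta=C\eps^{1/(n+1)}$. Thus $\dot\gamma_0^\eps\to\log_\psi\phi$ uniformly, and the proposition follows.
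\end{proof}

\begin{proof}[Proof of Theorem \ref{volthm}]
Let $a=p-1$. We first check that for $\phi\in\HH$ with $E(\phi)=0$,
\begin{equation}\label{equiv}
C^{-1}L_p(\phi)\le1+\log\Xi(\phi)\le CL_p(\phi).
\end{equation}
We have $\Xi(\phi)=\int f_\phi^p\,e^{-a\lambda\phi}\mu_0$, and $\phi$ vanishes somewhere. So the upper bound follows from Lemma \ref{pluri}(1). Conversely, $\int\phi\,\mu_\phi\le0$ by \eqref{conc}, and Jensen's inequality gives $aH(\phi|0)\le\log\Xi(\phi)$. Jensen's inequality and Tian's estimate also give
\[
\alpha\sup\phi\le\alpha\int(\sup\phi-\phi)\,\mu_\phi\le H(\phi|0)+C .
\]
The lower bound now follows from $\|f_\phi\|_{L^p}^p\le e^{a\lambda\sup\phi}\,\Xi(\phi)$.

The rest is a flow interchange argument in the sense of \cite{MMS}. Let $\phi\in\HH$ with $E(\phi)=0$, and let $A\tau<1$. Choose $\psi_j\in\HH$ with $E(\psi_j)=0$ converging to $W_\tau\phi$ in $C^4$. By Theorem \ref{LW}, $\log_{\psi_j}\phi+\tau(s_{\psi_j}-\bar s)\to0$ uniformly. The densities in \eqref{dXi} are uniformly bounded along $\psi_j$. Hence Propositions \ref{convex} and \ref{lyap} give
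\[
\Xi(\phi)\ge\Xi(\psi_j)-\tau\,\Xi'_{\psi_j}[s_{\psi_j}-\bar s]-o(1)\ge(1-A\tau)\,\Xi(\psi_j)-o(1).
\]

Suppose $\phi_0\in\HH$. After adding a constant, $E(\phi_0)=0$. Apply the preceding step $N$ times with $\tau=t/N$, each time to a sufficiently close smooth approximation, and use that $W_\tau$ is $1$-Lipschitz. Letting $N\to\infty$, we find that $\phi_t$ is a $d$-limit of potentials $\chi_j\in\HH$ with $E(\chi_j)=0$ and $\limsup\Xi(\chi_j)\le e^{At}\Xi(\phi_0)$. By \eqref{equiv} and lower semicontinuity, $L_p(\phi_t)\le C(L_p(\phi_0)+t)$.

For general $\phi_0$ with $L_p(\phi_0)<\infty$, approximate $f_{\phi_0}$ in $L^p$ by smooth positive probability densities. By Yau's theorem and the stability of solutions \cite{GZ}, the corresponding normalized potentials are smooth and converge uniformly to $\phi_0$. The estimate passes to the limit by Theorem \ref{MM}. The oscillation bound is Lemma \ref{pluri}(1).
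\end{proof}

\section{The Consistency Theorem}\label{conssec}

The idea is as follows. By Lemma \ref{breg}, a KEMM at distance $\eps$ from a smooth flow soon has relative entropy $O(\eps^2)$. It is then much closer than $\eps$ to another smooth potential, from which we restart the smooth flow. The errors decay fast enough that infinitely many restarts fit into a finite time.

\begin{lemma}\label{approx}
Let $\psi$ lie in a bounded family, and let $\chi\in\Hb$ satisfy $d(\chi,\psi)\le\delta\le1$ and $H(\chi|\psi)\le\delta^2$. Put $u=\chi-\psi$, $U=\{\mu_\chi>2\mu_\psi\}$ and $R=(\int_Uu^2\mu_\chi)^{1/2}$. Then
\[
\|u\|_1\le C\delta,\qquad R\le C\delta\|u\|_\infty,\qquad\text{and}\quad R\le C\delta^{5/4}\ \text{ if }n\le2 .
\]
If $\psi+\zeta\in\HH$ and $\omega_{\psi+\zeta}\le2\omega_\psi$, then
\begin{equation}\label{approxeq}
C^{-1}d(\chi,\psi+\zeta)\le\|u-\zeta\|_{L^2(\mu_\chi+\mu_\psi)}\le C\big(\|u-\zeta\|_0+\delta\|\zeta\|_\infty+R\big).
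\end{equation}
\end{lemma}

\begin{proof}
The bound on $\|u\|_1$ follows from \eqref{darvas} and \eqref{Ibound}. By \eqref{hell}, $\mu_\psi(U)\le\mu_\chi(U)\le C\delta^2$. This gives the first bound on $R$. It also gives \eqref{approxeq}, by \eqref{darvas} and splitting $M$ into $U$ and its complement.

Let $n\le2$. By Lemma \ref{pluri}(2), the positive part of $u$ contributes at most $C\delta^{2+2/3}$ to $R^2$. For the negative part use $xy\le(x\log x-x+1)+e^y$ with $x=\mu_\chi/\mu_\psi$ and $y=c\,u_-^2/(4\delta)$. Lemma \ref{pluri}(3) and H\"older's inequality give
\[
\int_Uu_-^2\,\mu_\chi\le C\delta\big(H(\chi|\psi)+\mu_\psi(U)^{3/4}\big)\le C\delta^{5/2}.\qedhere
\]
\end{proof}

Set $k=n+5$, so that $W^{k,2}\subset C^{4,\alpha}$. We record the standard stability of smooth solutions in a form that can be iterated.

\begin{lemma}\label{stab}
Let $\psi_t$, $T$ and $\tau$ be as in Theorem \ref{consthm}. There are $r_0,A_1>0$ such that the following holds. If $0\le t'\le\tau/2$ and $\chi\in C^\infty(M)$ satisfies $\|\chi-\psi_{t'}\|_k\le r_0$, then the Calabi flow with $\chi_{t'}=\chi$ exists on $[t',T]$, stays in a fixed bounded family, and satisfies
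\[
\|\chi_t-\psi_t\|_k\le e^{A_1(t-t')}\|\chi-\psi_{t'}\|_k .
\]
Moreover $\|\chi_t-\psi_t\|_{C^m}\le C_m\|\chi-\psi_{t'}\|_k$ for $t\in[\tau,T]$ and all $m$.
\end{lemma}

\begin{proof}
The difference $v=\chi_t-\psi_t$ solves $\dot v=-\Delta_{\psi_t}^2v-\Ric(\omega_{\psi_t})\cdot\ddb v+Q(v)$. Here $Q$ is a smooth function of the derivatives of $v$ of order at most four, vanishing to second order at $0$. While $\|v\|_k$ is small, Moser's inequality gives $\|Q(v)\|_{k-2}\le C\|v\|_k\|v\|_{k+2}$. G{\aa}rding's inequality then gives $\frac d{dt}\|v\|_k^2\le2A_1\|v\|_k^2$. By \cite{CH}, the flow continues as long as it is bounded in $C^{3,\alpha}$ and uniformly positive, and such bounds yield bounds on all derivatives after any positive time. This proves the first statement. On $[3\tau/4,T]$, $v$ solves a linear parabolic equation whose coefficients are bounded in $C^\infty$, which gives the last.
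\end{proof}

\begin{proof}[Proof of Theorem \ref{consthm}]
The case $\eps=0$ is contained in Theorem \ref{MM}. Since $L_p$ increases with $p$, we may assume $p<\frac{n+2}{n+1}$. Let $L=L_p(\phi_0)$ if $n\ge3$, and $L=1$ if $n\le2$. In the first case $L_p(\phi_t)\le CL$ on $[0,T]$ by Theorem \ref{volthm}. Put
\[
\kappa=\frac1{2k},\qquad t_j=\frac\tau2(1-2^{-j}),\qquad\eps_j=4^{-kj}\eps,\qquad\delta_j=A_22^{j/2}\eps_j,
\]
where $A_2\ge1$ is chosen below. Note that $\sum\delta_j^{1/2}\le C\eps^{1/2}$. We construct smooth Calabi flows $\psi^j_t$ on $[t_j,T]$, starting with $\psi^0=\psi$, such that
\begin{equation}\label{induct}
d(\phi_t,\psi_t^j)\le\eps_j,\qquad\|\psi^j_t-\psi_t\|_k\le A_3e^{A_1t}\sum_{i<j}\delta_i^{1/2}.
\end{equation}
If $c$ is small, the last quantity is at most $r_0$ for all $j$. So all these flows lie in one bounded family, and no constant below depends on $j$.

Suppose $\psi^j$ is given. Lemma \ref{breg} gives
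\[
D^+d^2(\phi_t,\psi^j_t)\le-H(\phi_t|\psi_t^j)+C\eps_j^2 .
\]
Since $0\le d^2\le\eps_j^2$ and $t_{j+1}-t_j=\tau2^{-j-2}$, there is $t'\in[t_j,t_{j+1}]$ with $H(\phi_{t'}|\psi^j_{t'})\le C2^j\eps_j^2$. For a suitable $A_2$, Lemma \ref{approx} therefore applies to $u=\phi_{t'}-\psi^j_{t'}$ with $\delta=\delta_j$. It gives $R\le CL\delta_j^{1+\kappa}$, where for $n\ge3$ we use Lemma \ref{pluri}(2).

Smooth $u$ by the heat operator of $\omega$, setting $\zeta=e^{r^2\Delta}u$ with $r=\delta_j^\kappa$. Then
\[
\|u-\zeta\|_0\le Cr\|u\|_1\le C\delta_j^{1+\kappa},\qquad\|\zeta\|_k\le Cr^{-k}\|u\|_0\le A_3\delta_j^{1/2},
\]
which fixes $A_3$. Let $\psi^{j+1}$ be the Calabi flow equal to $\psi^j_{t'}+\zeta$ at time $t'$. Lemma \ref{stab} gives the second inequality in \eqref{induct} for $j+1$. By \eqref{approxeq},
\[
d(\phi_{t'},\psi^{j+1}_{t'})\le CL\delta_j^{1+\kappa}\le CL\,2^j\eps_j^{1+\kappa}=CL\eps^\kappa\,\eps_j .
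\]
Since $1/\kappa=2n+10$, we have $L\eps^\kappa\le c^\kappa$. So the right side is at most $\eps_{j+1}$ if $c$ is small. The bound persists for later times by Theorem \ref{MM}, which completes the induction.

By Lemma \ref{stab}, $\|\psi_t^j-\psi_t\|_{C^m}\le C_m\eps^{1/2}$ on $[\tau,T]$ for all $j$ and $m$. A subsequence of $\psi^j$ thus converges smoothly to a Calabi flow on $[\tau,T]$. Since $\eps_j\to0$, this flow is $\phi_t$.
\end{proof}

\section{Convergence results}\label{convsec}

\subsection{Classes containing an extremal metric}

For $g$ in the identity component of the automorphism group, let $g^\star\phi$ be the potential of $g^*\omega_\phi$ with $E(g^\star\phi)=E(\phi)$. Thus $g^\star\phi=g^*\phi+g^\star0$. This action preserves $d$ and sup-norm distances, and changes $\bar\nu$ by a constant. It therefore preserves $\BB$ and commutes with the KEMM.

Fix an extremal potential $\psi$. We recall some standard facts \cite{Cal,Sz}. Let $\DD=\bar\del\nabla^{1,0}$ and $\LL=\re\DD^*\DD$, both taken with respect to $\omega_\psi$. Let $\mathfrak k$ be the space of real functions $v$ with $\DD v=0$, and put $X_v=\re\nabla^{1,0}v$. The fields $JX_v$ generate a compact group $K$ of holomorphic isometries, whose complexification is $G=K\exp\{X_v:v\in\mathfrak k\}$. The curve
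\[
\psi^v_\theta=\exp(\theta X_v)^\star\psi+\theta\int v\,\mu_\psi
\]
is a smooth geodesic with initial velocity $v$. Hence
\[
\MM=\{g^\star\psi+c:g\in G,\ c\in\mathbb R\}=\{\psi_1^v:v\in\mathfrak k\}
\]
consists of extremal potentials, and its closed $d$-balls are compact in $C^\infty$. Since $K$ preserves $s_\psi$, the automorphisms $\sigma_t$ are central in $G$. So the Calabi flow from any $\psi'\in\MM$ is $\sigma_t^\star\psi'$.

\begin{prop}\label{growth}
There are $c_0,\eps_0>0$ with the following property. If $\chi\in\Hb$, if $\psi'$ is a nearest point to $\chi$ in $\MM$, and if $\|\chi-\psi'\|_\infty\le\eps_0$, then $\BB(\psi',\chi)\ge c_0\,d^2(\psi',\chi)$.
\end{prop}

\begin{proof}
By the group action we may take $\psi'=\psi$. If the claim fails, there are $\chi_j$ with
\[
\|\chi_j-\psi\|_\infty\to0,\qquad\eps_j:=d(\chi_j,\psi)=d(\chi_j,\MM)>0,\qquad\BB(\psi,\chi_j)=o(\eps_j^2).
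\]
Then $\eps_j\to0$, and $H(\chi_j|\psi)\le C\eps_j^2$ by \eqref{bregent}. By Lemma \ref{approx}, a subsequence of $v_j=(\chi_j-\psi)/\eps_j$ converges in $L^2$ to some $v\in W^{1,2}$, and for every smooth $\xi$
\begin{equation}\label{strong}
\limsup_j\|v_j-\xi\|_{L^2(\mu_{\chi_j}+\mu_\psi)}\le C\|v-\xi\|_0 .
\end{equation}
It suffices to prove $v\in\mathfrak k$. Indeed, in that case $\psi^v_{\eps_j}=\psi+\eps_jv+O(\eps_j^2)$ lies in $\MM$, and \eqref{approxeq} gives $d(\chi_j,\psi^v_{\eps_j})=o(\eps_j)$, a contradiction.

Below, integrals without a measure are taken against $\mu_\psi$. Fix a smooth $\zeta$, and put $\psi_j=\psi+\eps_j\zeta$ and $\varrho_j^\zeta=\varrho(\psi_j,\chi_j)$. We claim that for all smooth $\eta$,
\begin{equation}\label{rholimit}
\lim_j\eps_j^{-2}\int\eta\,\varrho_j^\zeta=\frac12\int\eta\,|\del(v-\zeta)|^2 .
\end{equation}
It is enough to prove the upper bound for $\eta=1$ and the lower bound for $\eta\ge0$.

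For the upper bound, use \eqref{rho} together with $E(\chi_j)\ge E(\psi+\eps_j\xi)+\eps_j\int(v_j-\xi)\mu_{\chi_j}$, which is \eqref{conc}. Expanding $E$ to second order at $\psi_j$ gives
\[
\int\varrho^\zeta_j\,\mu_{\psi_j}\le\frac{\eps_j^2}2\int|\del(\xi-\zeta)|^2+O(\eps_j^3)+\eps_j\int(v_j-\xi)(\mu_{\psi_j}-\mu_{\chi_j}).
\]
By \eqref{hell} and \eqref{strong}, the last term is at most $\eps_j^2(C_\zeta\|v-\xi\|_0+o(1))$. Divide by $\eps_j^2$, let $j\to\infty$, and then let $\xi\to v$ in $W^{1,2}$.

For the lower bound, let $Y$ be a smooth $(1,0)$ vector field and let $\gamma$ be the geodesic from $\psi_j$ to some $\chi\in\HH$. Evaluating $\omega+\ddb\gamma\ge0$ on $2\del_z-\eps_jY$ gives, in the sense of distributions,
\[
\ddot\gamma\ge2\eps_j\re Y\dot\gamma-\eps_j^2\,\omega_\gamma(Y,\bar Y).
\]
Multiply by $(1-\theta)\eta$, integrate, and move the spatial derivatives off $\gamma$. With $u=\chi-\psi_j$ and $\varrho=\varrho(\psi_j,\chi)$, we have $\int_0^1(1-\theta)\ddot\gamma\,d\theta=\varrho$, and $|\gamma_\theta-\psi_j-\theta u|\le\varrho$ by convexity in $\theta$. Hence
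\[
\int\eta\varrho\ge\eps_j\int\eta\re Yu-\frac{\eps_j^2}2\int\eta\,|Y|^2_{\psi_j}-C\eps_j\|\varrho\|_{L^1}-C\eps_j^2\|u\|_{L^1},
\]
where $C$ depends on $\eta$, $Y$ and $\psi$. This inequality is preserved under $d$-limits, so it holds for $\chi=\chi_j$. In that case $\|\varrho\|_{L^1}=O(\eps_j^2)$ by the upper bound. Thus
\[
\liminf_j\eps_j^{-2}\int\eta\varrho_j^\zeta\ge\int\eta\Big(\re Y(v-\zeta)-\frac12|Y|^2\Big).
\]
Letting $Y\to\nabla^{1,0}(v-\zeta)$ in $L^2$ proves \eqref{rholimit}.

Now put $h=s_\psi-\bar s$ and $h_j=s_{\psi_j}-\bar s$. The linearization of scalar curvature at $\psi$ is $\zeta\mapsto-\LL\zeta+\del h\cdot\del\zeta$. Hence $h_j\mu_{\psi_j}=(h-\eps_jS\zeta+O(\eps_j^2))\mu_\psi$, where
\[
\int\xi\,S\zeta=\int\xi\,\LL\zeta+\int h\,\del\xi\cdot\del\zeta .
\]
Also $\nu(\psi_j)-\nu(\psi)=-\eps_j\int h\zeta+\frac12\eps_j^2\int\zeta S\zeta+O(\eps_j^3)$. By the definition of $\BB$,
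\[
\BB(\psi,\chi_j)-\BB(\psi_j,\chi_j)=\nu(\psi_j)-\nu(\psi)+\int h\,(\eps_jv_j-\varrho_j^0)-\int h_j\big(\eps_j(v_j-\zeta)-\varrho_j^\zeta\big)\mu_{\psi_j}.
\]
The left side is at most $o(\eps_j^2)$, because $\BB(\psi_j,\chi_j)\ge0$. Divide by $\eps_j^2$, and use \eqref{rholimit} for $\zeta$ and for $0$. This gives
\[
0\ge\int vS\zeta-\frac12\int\zeta S\zeta+\frac12\int h\big(|\del(v-\zeta)|^2-|\del v|^2\big)=\int v\,\LL\zeta-\frac12\int\zeta\,\LL\zeta .
\]
Rescaling $\zeta$ shows that $\LL v=0$ weakly. So $v$ is smooth and $\DD v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convthm}]
Let $\tilde\phi_t=\sigma_{-t}^\star\phi_t$. For each $\psi'\in\MM$, \eqref{diss} applied to the flow $\sigma_t^\star\psi'$ gives
\begin{equation}\label{fejer}
D^+d^2(\tilde\phi_t,\psi')\le-2\BB(\psi',\tilde\phi_t)\le0 .
\end{equation}

Assume first that $L_p(\phi_0)<\infty$, where we may take $p<\frac{n+2}{n+1}$. Since $|\log(\sigma_t^*\mu_0/\mu_0)|\le C|t|$, Theorem \ref{volthm} gives $L_p(\tilde\phi_t)\le C(1+t)$. Let $y(t)=d^2(\tilde\phi_t,\MM)$, and let $\psi'_t\in\MM$ be a nearest point. By \eqref{fejer}, $y$ is nonincreasing and the $\psi'_t$ lie in a bounded family. So Lemma \ref{pluri}(2) gives
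\begin{equation}\label{N}
N(t):=\|\tilde\phi_t-\psi'_t\|_\infty\le C(1+t)\,y(t)^{\frac1{2n+2}}.
\end{equation}
Let $\gamma$ be the geodesic from $\psi'_t$ to $\tilde\phi_t$, and let $\theta=\min(1,\eps_0/N(t))$. Then $\psi'_t$ is also a nearest point to $\gamma_\theta$, and $\|\gamma_\theta-\psi'_t\|_\infty\le\eps_0$. By Lemma \ref{breg} and Proposition \ref{growth},
\[
\BB(\psi'_t,\tilde\phi_t)\ge\theta^{-1}\BB(\psi'_t,\gamma_\theta)\ge c_0\theta\,y .
\]
Therefore
\begin{equation}\label{ode}
D^+y\le-2c_0\min\big(1,\eps_0/N(t)\big)\,y .
\end{equation}
We now alternate between \eqref{N} and \eqref{ode}. First, $N\le C(1+t)$ gives $y\to0$. Then $N=o(t)$, so $y$ decays faster than every power of $t$. Hence $N\to0$, and finally $y\le Ce^{-2c_0t}$.

By \eqref{fejer}, $d(\tilde\phi_{t'},\psi'_t)\le\sqrt{y(t)}$ for all $t'\ge t$. So $\tilde\phi_t$ converges to some $\phi_\infty\in\MM$, with $d(\tilde\phi_t,\phi_\infty)\le Ce^{-c_0t}$. Apply Theorem \ref{consthm}, with $\tau=1$ and $T=2$, to the smooth flow $r\mapsto\sigma_r^\star\phi_\infty$ and the KEMM $r\mapsto\sigma_{-t}^\star\phi_{t+r}$. Its hypothesis holds for all large $t$, because the distance decays exponentially while $L_p(\tilde\phi_t)$ grows at most linearly. Thus $\phi$ is a smooth Calabi flow on $[t+1,t+2]$, and $\|\tilde\phi_{t+1}-\phi_\infty\|_{C^m}\le C_me^{-c_0t/2}$. This proves (1) and (2) when $L_p(\phi_0)<\infty$.

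For general $\phi_0\in\Hb$, choose $\phi_0^j\in\HH$ converging to $\phi_0$. Then $d(\tilde\phi_t,\tilde\phi^j_t)\le d(\phi_0,\phi_0^j)$ for all $t$, and each $\tilde\phi_t^j$ converges to a point of the closed set $\MM$. This proves (1). If $n\le2$, then (1) and the last sentence of Theorem \ref{consthm} show that $\phi_t\in\HH$ for some $t$. Restarting at that time proves (2).
\end{proof}

\subsection{Movements which never become bounded}

For $n\geq3$, finite entropy does not control the distance $d$, as was shown in \cite{DGL}. We use a quantitative example of this failure as a test point in \eqref{evi}.

\begin{proof}[Proof of Theorem \ref{negthm}]
For $N\in\mathbb N$, let $F_N$ be the set of $\phi_0\in\EE^q$ such that $\|\phi_t\|_\infty\le N$ for some $t\in[0,N]$. It is closed, by the continuity of the semigroup. By Baire's theorem it suffices to show that every $\psi\in\HH$ is a $d_q$-limit of points outside $F_N$.

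Take holomorphic coordinates $x$ near a point, and a cutoff $\eta$ supported in $|x|<1/2$ and equal to $1$ near $0$. For small $\eps>0$ put
\[
r=\exp(-\eps^{-n}),\qquad u=\eps\,\eta\log(|x|^2+r^2),\qquad\chi=\psi+u\in\HH .
\]
Then $|u|\le C\min(\eps^{1-n},|\log|x||)$ in the chart. The eigenvalues of $\ddb\log(|x|^2+r^2)$ are $(|x|^2+r^2)^{-1}$, with multiplicity $n-1$, and $r^2(|x|^2+r^2)^{-2}$. Hence $f_\chi\le C$ outside the chart, and inside it
\[
f_\chi\le C|x|^{2-2n}+C\eps^nr^2(|x|^2+r^2)^{-n-1}.
\]
The first term is a fixed function in $L^{p}$ for some $p>1$. The second has integral at most $C\eps^n$ and is at most $Cr^{-2n}$. It follows that
\[
H(\chi|\psi)\le C,\qquad\|u\|_{L^1(\mu_\chi+\mu_\psi)}\le C,\qquad d_q(\chi,\psi)\le C\eps^{\frac nq+1-n}.
\]
By \eqref{CT} and \eqref{rho}, we also have $\nu(\chi)\le C$ and $\|\log_\psi\chi\|_{L^1}\le C$. On $|x|\le r$ we have $f_\chi\ge c\eps^nr^{-2n}$ and $|u|\ge\eps^{1-n}$. So $D:=d(\psi,\chi)$ satisfies $D^2\ge c\eps^{2-n}$, which tends to infinity.

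Fix $\Lambda>0$, and let $\phi_0=\gamma_\theta$ be the point with $\theta=\Lambda/D^2$ on the geodesic from $\psi$ to $\chi$. Since $q<n$,
\[
d_q(\psi,\phi_0)=\theta\,d_q(\psi,\chi)\le C\Lambda\eps^{\frac nq-1}\to0\qquad\text{as }\eps\to0 .
\]
Suppose $\|\phi_t\|_\infty\le N$ for some $t\le N$. Then $\|\log_\psi\phi_t\|_\infty\le C_N$ by \eqref{logfacts}, and $\bar\nu(\phi_t)\ge-C_N$ because $\BB(\psi,\phi_t)\ge0$. Here $C_N$ is independent of $\eps$ and $\Lambda$. By \eqref{evi},
\[
d^2(\phi_t,\chi)\le(1-\theta)^2D^2+C_N\le D^2-\Lambda+C_N .
\]
On the other hand, Lemma \ref{loglemma} gives
\[
d^2(\phi_t,\chi)\ge\|\log_\psi\chi-\log_\psi\phi_t\|^2_{L^2(\mu_\psi)}\ge D^2-2\|\log_\psi\phi_t\|_\infty\|\log_\psi\chi\|_{L^1(\mu_\psi)}\ge D^2-C_N .
\]
For $\Lambda>2C_N$ these inequalities are incompatible. So $\phi_0\notin F_N$ for all small $\eps$.
\end{proof}

\end{document}
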